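\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\m}{\mathrm{m}}
\newcommand{\mb}{\overline{\mathrm{m}}}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Lb}{\overline{\mathcal L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Av}{\operatorname{Av}_\sigma}

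\title{Multivariate polynomials with small dynamical Mahler measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R06; Secondary 11G50, 37F10, 37P30}
\keywords{Dynamical Mahler measure, Lehmer's question, Lang's height conjecture, preperiodic curves, symmetries of Julia sets}

\begin{document}

\begin{abstract}
Let $f$ be a monic integer polynomial of degree $d\geq 2$ that is not conjugate to a power map or, up to sign, to a Chebyshev polynomial. We prove that an irreducible integer polynomial involving at least two variables either defines a union of preperiodic curves or has dynamical Mahler measure at least $c(d)\log\diam\J_f$, where $\J_f$ is the Julia set and $c(d)>0$ depends only on $d$. For a curve of bidegree $(D_1,D_2)$ and geometric genus $\gamma$, the bound improves by the factor $D_1D_2/(\gamma+D_1+D_2-1)$. Both bounds are unconditional and are sharp up to the value of $c(d)$.
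\end{abstract}

\maketitle

\section{Introduction}

Carter, Lal\'in, Manes, Miller, and Mocz \cite{CLMMM} attached a multivariate Mahler measure to a polynomial dynamical system. Assuming the dynamical Lehmer conjecture, they described the two-variable integer polynomials of measure zero. Here we determine the order of magnitude of the smallest positive values of this measure, uniformly in the dynamical system. We first recall the classical setting and the notions from dynamics that we need.

\subsection{Mahler measure}
The {\bf Mahler measure} $\m(P)$ of a nonzero polynomial $P\in\C[x_1,\dots,x_n]$ is the mean of $\log|P|$ on the unit torus. It is nonnegative on integer polynomials, and two questions arise. The first is when it vanishes. This was answered by Kronecker for one variable, and for several variables the answer is again given by cyclotomic polynomials \cite{Boyd}. The second, raised by Lehmer \cite{Lehmer} and still open, is whether its positive values are bounded away from zero.

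\subsection{Arithmetic dynamics}
Let $f\in\C[z]$ be monic of degree $d\geq2$, and write $f^k$ for its $k$-th iterate. The points with bounded orbit form the {\bf filled Julia set} $\K_f$. Its boundary is the {\bf Julia set} $\J_f$, whose equilibrium measure we denote by $\mu_f$. The set $\J_f$ has capacity $1$, so $\diam\J_f\geq2$ by \cite[Theorem 5.3.4]{Ransford}.

We call $f$ {\bf exceptional} if it is affinely conjugate to $z^d$ or to $\pm T_d$, where $T_d(z+z^{-1})=z^d+z^{-d}$. An irreducible curve in $\PP^1\times\PP^1$ is {\bf preperiodic} if it has only finitely many images under the iterates of $(f,f)$.

Two conjectures predict lower bounds for positive canonical heights of points. In the dynamical Lehmer conjecture \cite[Conjecture 3.25]{Silverman} the map is fixed and the degree of the point varies. In the dynamical Lang conjecture \cite[Conjecture 4.98]{Silverman} the field is fixed, and the bound grows linearly with the height of the map. Our theorem gives a bound of both kinds at once for hypersurfaces.

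\subsection{Dynamical Mahler measure and statement of results}
Following \cite{CLMMM}, for nonzero $P\in\C[x_1,\dots,x_n]$ put
\[
\m_f(P)=\int\cdots\int\log|P(z_1,\dots,z_n)|\,d\mu_f(z_1)\cdots d\mu_f(z_n).
\]
Let $f\in\Z[z]$ be monic and not exceptional. Under the dynamical Lehmer conjecture, \cite[Theorem 1.5]{CLMMM} shows that an irreducible $P\in\Z[x,y]$ that involves both variables and has $\m_f(P)=0$ divides a product of polynomials
\begin{equation}\label{eq:special}
\tilde f^k(x)-L(\tilde f^l(y)).
\end{equation}
Here $k,l\geq0$, the polynomial $L$ is linear and commutes with an iterate of $f$, and $\tilde f$ has least degree among the nonlinear polynomials commuting with an iterate of $f$. In \cite{CLMM} the conjecture is replaced by the hypothesis that all preperiodic points lie in $\J_f$.

By a formula of Chambert-Loir and Thuillier \cite{CT}, $\m_f(P)$ is a canonical height of the hypersurface $P=0$. The unconditional description of the polynomials of measure zero can therefore be deduced from the dynamical Bogomolov theorem of Ghioca, Nguyen, and Ye \cite{GNY18,GNY19} (see also \cite{MSW}). The strongest uniform lower bound that we know in the literature is due to Ji and Yap \cite[Theorem 1.5]{JY}, following work of DeMarco, Krieger, and Ye \cite{DKY} and of Mavraki and Schmidt \cite{MS}. It bounds the height of a hypersurface that is not weakly special from below by a constant times the height of the map. That constant depends on $d$, on the number of variables, and on the degree of the hypersurface.

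In the setting of \cite{CLMMM} we remove the last two dependences.

\begin{thm}\label{thm:main}
For each $d\geq2$ there is a constant $c(d)>0$ with the following property. Let $f\in\Z[z]$ be monic of degree $d$ and not exceptional. Let $P\in\Z[x_1,\dots,x_n]$ be irreducible and involve at least two variables. Then exactly one of the following holds.
\begin{enumerate}
\item $P$ involves exactly two variables $x,y$ and divides, in $\C[x,y]$, a product of polynomials of the form \eqref{eq:special}. In this case $\m_f(P)=0$.
\item $\m_f(P)\geq c(d)\log\diam\J_f$.
\end{enumerate}
\end{thm}

For example, when $f(z)=z^2+t$ the lower bound has the order of $\log(2+|t|)$. The theorem contains \cite[Theorem 1.5]{CLMMM}, without the conjectural hypothesis and with the full converse.

We deduce it from a stronger statement over the ring $\Zb\subset\C$ of all algebraic integers. If $K$ is a number field over which the objects at hand are defined, we write $\Av$ for the average over the embeddings $\sigma\colon K\to\C$. Enlarging $K$ does not change such averages.

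\begin{defn}
For $f\in\Zb[z]$ monic of degree $d\geq2$ and nonzero $P\in\Zb[x_1,\dots,x_n]$, set
\[
\mb_f(P)=\Av\m_{\sigma f}(\sigma P),\qquad h(f)=\Av\log\diam\J_{\sigma f}\geq\log 2.
\]
We call $P$ {\bf primitive} if its coefficients generate the unit ideal of $\Zb$.
\end{defn}

Up to factors depending on $d$, the quantity $h(f)$ is $1$ plus the Weil height of the translation conjugate of $f$ that has no term of degree $d-1$.

\begin{thm}\label{thm:genus}
For each $d\geq2$ there is a constant $c(d)>0$ with the following property. Let $f\in\Zb[z]$ be monic of degree $d$ and not exceptional. Let $P\in\Zb[x_1,\dots,x_n]$ be primitive, be irreducible over $\Qb$, and involve all $n$ variables.
\begin{enumerate}
\item Suppose that $n=2$ and that the curve $P=0$ is not preperiodic. If $D_1,D_2$ are the degrees of its two projections and $\gamma$ is its geometric genus, then
\[
\mb_f(P)\geq c(d)\,h(f)\,\frac{D_1D_2}{\gamma+D_1+D_2-1}\geq c(d)\,h(f).
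\]
\item If $n\geq3$, then $\mb_f(P)\geq c(d)\,h(f)$.
\end{enumerate}
\end{thm}

The second inequality in (1) is the genus bound $\gamma\leq(D_1-1)(D_2-1)$. Even for a single map $f$, the first inequality is stronger than a Lehmer bound: on non-preperiodic curves of bounded genus, the measure grows at least linearly in $\min(D_1,D_2)$. The constant does not depend on the field of definition.

The results have three limitations. The constant $c(d)$ comes from a compactness argument and is not explicit. The map must be a monic polynomial with integral coefficients, whereas \cite{JY} allows all rational maps. Finally, we prove nothing about polynomials $P$ in one variable, where the dynamical Lehmer conjecture remains open; see \cite{HS,Mello} for recent progress.

The proof runs as follows. If a curve has small measure, the arithmetic Hodge index theorem shows that the two pullbacks of $\mu_f$ to it are nearly proportional. After a number of iterations determined by the genus, most local branches of the curve become approximate symmetries of $\J_f$. We show, uniformly in $f$, that among many approximate symmetries some must be extremely close to each other. A resultant shows that branches of distinct curves cannot be so close. Hence two iterates of the curve coincide.

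Several of these ideas have earlier sources. The use of the Hodge index theorem for problems of Bogomolov type goes back to Zhang \cite{Zhang92}, and in dynamics to Yuan and Zhang \cite{YZ}. Levin's theorem on symmetries \cite{Levin} is also central in \cite{GNY19}. The counting of univalent branches comes from the theory of laminar currents \cite{BLS,Dujardin}, and it is combined with Levin's theorem in \cite{DFG}. Treating bounded and degenerating maps separately at each place is the scheme of \cite{DKY,JY}.

The paper has the following plan. Section \ref{sec:dynamics} contains estimates for $\mu_f$ that are uniform in $f$, and Section \ref{sec:arith} contains the arithmetic inequalities. Preperiodic curves are treated in Section \ref{sec:zero}, and approximate symmetries in Section \ref{sec:sym}. We prove the two theorems in Section \ref{sec:proof}. In Section \ref{sec:sharp} we show that they are sharp and give an application.

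\section{Uniform estimates from complex dynamics}\label{sec:dynamics}

We write $B(z,r)$ for the open disc of center $z$ and radius $r$, and we normalize $dd^c=\frac1{2\pi}\Delta$. Let $f\in\C[z]$ be monic of degree $d\geq2$, and abbreviate
\[
\mu=\mu_f,\qquad R=\diam\J_f\geq2,\qquad g(z)=\int\log|z-w|\,d\mu(w).
\]
The following facts are standard \cite{Brolin,Ransford}. The function $g$ is nonnegative, vanishes exactly on $\K_f$, satisfies $g\circ f=dg$, and is jointly continuous in $(f,z)$. The measure $\mu=dd^cg$ has support $\J_f$, has no atoms, and is invariant and mixing. For a holomorphic map $\varphi$ we put $\varphi^*\mu=dd^c(g\circ\varphi)$.

We call $f$ {\bf centered} if its coefficient of degree $d-1$ vanishes. This can be arranged by conjugating by a translation, and we assume it in this section. The barycenter of $\mu$ is then $0$, so the convex hull of $\J_f$ lies in $\overline{B(0,R)}$. By the Gauss--Lucas theorem applied to $f-w$ with $w\in\J_f$, this convex hull contains the critical points of $f$. The definition of $g$ gives
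\begin{equation}\label{eq:green}
|z|-R\leq e^{g(z)}\leq|z|+R.
\end{equation}

\begin{lem}\label{lem:basic}
For all $z,w\in\C$ the following hold.
\begin{enumerate}
\item $\log^+|z-w|\leq3\log R+g(z)+g(w)$.
\item $\mu(B(z,R^{-s}))\leq1/(s-1)$ for $s>1$.
\item If $k\geq0$ is an integer and $|z-w|\leq R^{-5dk}$, then $|g(z)-g(w)|\leq4d^{-k}\log R$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq:green}, $|z-w|\leq(2R+2)e^{g(z)+g(w)}$, and $2R+2\leq R^3$.

(2) If the disc contains a point $v\in\J_f$, then it lies in $B(v,R^{1-s})$, and
\[
0=g(v)\leq\mu(B(v,R^{1-s}))(1-s)\log R+\log R.
\]

(3) Put $\rho(z,w)=|z-w|/(R+|w|)$, and suppose that $\rho(z,w)\leq1$. On the segment from $w$ to $z$ we have $|f'|\leq d\,(2(R+|w|))^{d-1}$. By \eqref{eq:green},
\[
(R+|w|)^d\leq(3R)^de^{dg(w)}\leq(3R)^d(R+|f(w)|).
\]
Hence $\rho(f(z),f(w))\leq(12R)^d\rho(z,w)\leq R^{5d}\rho(z,w)$. We also have
\[
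e^{g(z)}\leq2(R+|w|)\leq6Re^{g(w)}\leq R^4e^{g(w)}.
\]
Now let $|z-w|\leq R^{-5dk}$. The first estimate gives $\rho(f^k(z),f^k(w))\leq1$. The second, applied to this pair, gives $d^k(g(z)-g(w))\leq4\log R$. The claim follows by symmetry.
\end{proof}

The next lemma bounds the mass of small discs from below. Its content is that the constants do not depend on $R$.

\begin{lem}\label{lem:heavy}
There are constants $\kappa_1,\kappa_2,\ldots>0$, depending only on $d$, and for each $f$ a Borel set $H_f\subset\J_f$, such that $\mu(H_f)\geq1/(8d)$ and
\[
\mu(H_f\cap B(z,R^{-s}))\geq\kappa_s\qquad\text{for all $z\in H_f$ and all integers $s\geq1$.}
\]
\end{lem}

\begin{proof}
We first find a set $H_0\subset\J_f$ with $\mu(H_0)\geq1/(4d)$ that is covered, for each $s$, by at most $n_s$ closed discs of radius $R^{-s-2}$, where $n_s$ depends only on $d$ and $s$. If $R\leq d^4$, we take $H_0=\J_f$.

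Suppose that $R>d^4$, and let $t$ be the largest value of $g$ at a critical point. The set $\{g\leq t\}$ is connected and has capacity $e^t$, so $R\leq4e^t$ by \cite[Theorem 5.3.2]{Ransford}. Therefore
\[
\int\log|f'|\,d\mu=\log d+\sum_{f'(w)=0}g(w)\geq\log(R/2)\geq\tfrac34\log R.
\]
The function $u=\frac12\log R-\log|f'|$ thus has integral at most $-\frac14\log R$. On $\J_f$ we have $|f'|\leq dR^{d-1}$, so $u\geq-d\log R$ there. By the maximal ergodic theorem, $u$ has nonnegative integral over the set where some Birkhoff sum of $u$ is positive. Let $H_0$ be the complement of that set in $\J_f$. Then $\int_{H_0}u\,d\mu\leq-\frac14\log R$, so $\mu(H_0)\geq1/(4d)$.

For $z\in H_0$ we have $|(f^k)'(z)|\geq R^{k/2}$ for every $k\geq1$. Fix $\beta\in\J_f$, so that $|f^k(z)-\beta|\leq R$. Taking the logarithmic derivative of $f^k-\beta$ shows that one of its $d^k$ roots lies within $d^kR^{1-k/2}\leq R^{1-k/4}$ of $z$. The choice $k=4s+12$ gives the required covering.

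In either case, give each disc of the $s$-th covering the weight $\kappa_s=2^{-s}/(8dn_s)$. The total weight of all the discs is at most $1/(8d)$. By Zorn's lemma there is a maximal family $\mathcal F$ of these discs such that $\mu(H_0\cap\bigcup\mathcal F)$ is at most the weight of $\mathcal F$. Put $H_f=H_0\setminus\bigcup\mathcal F$, so that $\mu(H_f)\geq1/(8d)$. A point $z\in H_f$ lies in a disc of the $s$-th covering that is not in $\mathcal F$. This disc is contained in $B(z,R^{-s})$, and by maximality it meets $H_f$ in a set of mass greater than $\kappa_s$.
\end{proof}

We also need the following case of a theorem of Levin; see \cite[Theorem 2.1]{DFG} for this formulation.

\begin{thm}[Levin \cite{Levin}]\label{thm:levin}
Suppose that $f$ is not exceptional, and let $U$ be a disc meeting $\J_f$. Let $\mathcal S$ be a family of holomorphic maps $\varphi\colon U\to\C$ such that each $\varphi^*\mu$ is a positive multiple of $\mu|_U$, so that in particular $\varphi^{-1}(\J_f)=\J_f\cap U$. If $\mathcal S$ is normal and has no constant limit function, then $\mathcal S$ is finite.
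\end{thm}

\section{Positivity and the Hodge index inequality}\label{sec:arith}

In this section $f\in\Zb[z]$ is monic of degree $d\geq2$. Under the sign $\Av$, the symbols $\mu$, $g$, $R$ refer to $\sigma f$, and all curves and functions are taken over $\C$ by means of $\sigma$.

Regard a nonzero $P\in\C[x_1,\dots,x_n]$ as a polynomial in $x_n$, with leading coefficient $q$ and roots $\alpha_i$. Integrating first in $x_n$ gives the dynamical Jensen formula of \cite[Section 3]{CLMMM}:
\begin{equation}\label{eq:jensen}
\m_f(P)=\m_f(q)+\int\sum_ig(\alpha_i(z_1,\dots,z_{n-1}))\,d\mu(z_1)\cdots d\mu(z_{n-1}).
\end{equation}
By induction, $\m_f(P)\geq\log|a|$, where $a$ is the lexicographically leading coefficient of $P$. A nonzero algebraic integer has norm of absolute value at least $1$. Hence $\mb_f$ is nonnegative on nonzero polynomials over $\Zb$. It is also additive on products and vanishes on units. Finitely generated ideals of $\Zb$ are principal. So by Gauss's lemma, every nonzero polynomial over $\Zb$ is an algebraic integer times a product of primitive polynomials that are irreducible over $\Qb$.

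Let $C$ be a smooth connected projective curve over $\Qb$, and let $X,Y$ be nonconstant rational functions on $C$. Denote by $\Gamma_{X,Y}\subset\PP^1\times\PP^1$ the image of $(X,Y)$. Let $P(x,y)$ be a primitive irreducible equation of $\Gamma_{X,Y}$, and let $e$ be the degree of $C\to\Gamma_{X,Y}$. We define
\[
\langle X,Y\rangle=\mb_f(P^e),\qquad\nu_X=\frac{X^*\mu}{\deg X}.
\]
Thus $\nu_X$ is the law of a point $p$ obtained by choosing $z$ according to $\mu$, and then choosing $p$ uniformly in the fiber $X^{-1}(z)$, counted with multiplicity. For all but finitely many $z$ we have
\[
P(z,y)^e=q(z)\prod_{p\in X^{-1}(z)}(y-Y(p)),
\]
where $q\in\Zb[x]$ is the leading coefficient of $P^e$ in $y$. So \eqref{eq:jensen} becomes
\begin{equation}\label{eq:pairing}
\frac{\langle X,Y\rangle}{\deg X}=\frac{\mb_f(q)}{\deg X}+\Av\int g(Y)\,d\nu_X,
\end{equation}
and both terms on the right are nonnegative.

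For a real function $\chi$ on a Riemann surface, let $\D(\chi)=\frac1{2\pi}\int|\nabla\chi|^2$ be its Dirichlet energy. For a signed measure $\rho$ on an open set $U$, put
\[
\|\rho\|_U^2=\sup_{\chi\in C_c^\infty(U)}\left(2\int\chi\,d\rho-\D(\chi)\right).
\]
We omit $U$ when it is the whole surface. This quantity is conformally invariant, increases with $U$, and is superadditive on disjoint open sets. When it is finite, scaling and smoothing $\chi$ give
\begin{equation}\label{eq:CS}
\left(\int\chi\,d\rho\right)^2\leq\|\rho\|_U^2\,\D(\chi)
\end{equation}
for every Lipschitz function $\chi$ with compact support in $U$.

\begin{prop}\label{prop:hodge}
We have $\langle f\circ X,Y\rangle=\langle X,f\circ Y\rangle=d\,\langle X,Y\rangle$ and
\[
\Av\|\nu_X-\nu_Y\|^2\leq\frac{2\langle X,Y\rangle}{\deg X\deg Y}.
\]
\end{prop}

\begin{proof}
We work over a totally complex number field $K$ and divide all intersection numbers by $[K:\Q]$. Let $\Lb$ be $\mathcal O(1)$ with the canonical adelic metric of $f$ \cite{Zhang95}. Then $f^*\Lb\cong d\Lb$ and $\Lb^2=0$. The section $1$ has $-\log\|1\|=g$ at the archimedean places. At the finite places the metric is the standard one, because $f$ is monic and integral.

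Let $\Lb_1,\Lb_2$ be the two pullbacks of $\Lb$ to $\PP^1\times\PP^1$. Their triple intersections vanish, since pulling back by $(f,f)$ multiplies each of them both by $d^3$ and by $d^2$. View $P$ as a section of a linear combination $\Lb_0$ of $\Lb_1$ and $\Lb_2$. The formula of Chambert-Loir and Thuillier \cite{CT} reads
\[
(\Lb_1\cdot\Lb_2\mid\operatorname{div}P)=\Lb_0\cdot\Lb_1\cdot\Lb_2+\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}\int\log\|P\|_v\,c_1(\Lb_1)_v\,c_1(\Lb_2)_v.
\]
At a finite place the measure is the Dirac mass at the Gauss point, and the integral vanishes because $P$ is primitive. At an archimedean place the measure is $\mu\otimes\mu$, and $\|P\|=|P|$ on its support. So the right side equals $\mb_f(P)$. The projection formula now gives $X^*\Lb\cdot Y^*\Lb=\langle X,Y\rangle$, and the first assertion follows.

The adelic $\Q$-line bundle $X^*\Lb/\deg X-Y^*\Lb/\deg Y$ has degree zero and curvature $\nu_X-\nu_Y$. Its self-intersection is $-2\langle X,Y\rangle/(\deg X\deg Y)$. Multiply its metric at each $\sigma$ by $e^{-\chi_\sigma}$. Here the smooth function $\chi_\sigma$ may be chosen freely for one embedding in each complex conjugate pair, and conjugation determines it for the other. This adds
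\[
\Av\left(2\int\chi_\sigma\,d(\nu_X-\nu_Y)-\D(\chi_\sigma)\right)
\]
to the self-intersection. The Hodge index theorem of Faltings and Hriljac, in the form \cite[Theorem 1.3]{YZ}, states that an integrable adelic line bundle of degree zero on $C$ has nonpositive self-intersection. We conclude by taking the supremum over the $\chi_\sigma$.
\end{proof}

The next lemma is a Liouville inequality for the branches of two curves. We write $\EE$ for expectation.

\begin{lem}\label{lem:liouville}
Let $(C_1,X_1,Y_1)$ and $(C_2,X_2,Y_2)$ be as above, with $\Gamma_{X_1,Y_1}\neq\Gamma_{X_2,Y_2}$. Choose $z$ according to $\mu$, and then choose $p_i\in X_i^{-1}(z)$ uniformly and independently. Then
\[
\Av\EE\log^+\frac1{|Y_1(p_1)-Y_2(p_2)|}\leq3h(f)+\frac{\langle X_1,Y_1\rangle}{\deg X_1}+\frac{\langle X_2,Y_2\rangle}{\deg X_2}.
\]
\end{lem}

\begin{proof}
Let $P_i$, $e_i$, $q_i$ be attached to $(X_i,Y_i)$ as above. The resultant of $P_1^{e_1}$ and $P_2^{e_2}$ with respect to $y$ is a nonzero element of $\Zb[x]$, so it has nonnegative measure. Writing it as a product of differences of roots, we get
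\[
-\Av\EE\log|Y_1(p_1)-Y_2(p_2)|\leq\frac{\mb_f(q_1)}{\deg X_1}+\frac{\mb_f(q_2)}{\deg X_2}.
\]
Lemma \ref{lem:basic}(1) is invariant under translation, and it gives
\[
\Av\EE\log^+|Y_1(p_1)-Y_2(p_2)|\leq3h(f)+\Av\int g(Y_1)\,d\nu_{X_1}+\Av\int g(Y_2)\,d\nu_{X_2}.
\]
Add the two inequalities and apply \eqref{eq:pairing}.
\end{proof}

We must also keep most conjugates of $f$ away from the exceptional maps. Let $\E$ be the set of monic centered exceptional polynomials of degree $d$. They are obtained from $z^d$ and $\pm T_d$ by conjugating by maps $z\mapsto uz$ with $u^{d-1}=\pm1$. Hence $\E$ is a finite Galois-stable subset of $\Zb[z]$. We measure distances between polynomials by the maximum norm $|\cdot|$ of the coefficients. We write $f^\circ$ for the centered polynomial conjugate to $f$ by a translation.

\begin{lem}\label{lem:remote}
There is $\eta=\eta(d)>0$ such that, whenever $f$ is not exceptional, the embeddings with $\operatorname{dist}(\sigma f^\circ,\E)<\eta$ contribute at most $h(f)/4$ to $h(f)=\Av\log R$.
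\end{lem}

\begin{proof}
Implied constants depend only on $d$. Let $E\in\E$. The polynomial $d^d(f^\circ-E)$ is nonzero and has coefficients in $\Zb$, so $\Av\log|\sigma(f^\circ-E)|\geq-d\log d$. For $w$ in the Julia set of $\sigma f^\circ$, both $w$ and the roots of $\sigma f^\circ-w$ lie in $\overline{B(0,R)}$. So $\log^+|\sigma(f^\circ-E)|=O(\log R)$, and therefore
\[
\Av\log^+|\sigma(f^\circ-E)|^{-1}=O(h(f)).
\]
For $\eta<1$, the proportion of embeddings in the statement is thus $O(h(f)/\log(1/\eta))$. At each of them $\sigma f^\circ$ has bounded coefficients, so $\log R=O(1)$. It suffices to take $\eta$ small.
\end{proof}

\section{Preperiodic curves and dynamical Mahler measure zero}\label{sec:zero}

Here we treat the first alternative of Theorem \ref{thm:main}. We use the same classification as \cite{CLMMM}. It builds on the work of Medvedev and Scanlon \cite{MeSc}.

\begin{prop}[{\cite[Theorem 1.5]{GNY19}}]\label{prop:GNY}
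Suppose that $f$ is not exceptional, and let $\Gamma\subset\PP^1\times\PP^1$ be an irreducible complex curve that is neither horizontal nor vertical. Then $\Gamma$ contains infinitely many preperiodic points of $(f,f)$ if and only if some polynomial \eqref{eq:special} vanishes on $\Gamma$.
\end{prop}

\begin{lem}\label{lem:zero}
Let $f\in\Zb[z]$ be monic and not exceptional. Let $P\in\Zb[x,y]$ be primitive, be irreducible over $\Qb$, and involve both variables. The curve $\Gamma$ defined by $P$ is preperiodic if and only if $P$ divides a polynomial \eqref{eq:special}. In that case $\mb_f(P)=0$.
\end{lem}

\begin{proof}
Suppose that $\Gamma$ is preperiodic. If a point of $\Gamma$ has preperiodic first coordinate, then its orbit lies on finitely many vertical lines and on finitely many nonvertical curves. The orbit is therefore finite, and Proposition \ref{prop:GNY} applies. Conversely, $L$ and $\tilde f$ commute with a common iterate of $f$. So an iterate of $(f,f)$ maps the zero set of \eqref{eq:special} into itself, and each of its components is preperiodic.

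For the last assertion, regard $x$ and $y$ as functions on the normalization of $\Gamma$. The ratio $\langle X,Y\rangle/\deg X$ depends only on $\Gamma_{X,Y}$. By Proposition \ref{prop:hodge}, it equals $d^k\mb_f(P)/\deg x$ for $(X,Y)=(f^k\circ x,f^k\circ y)$. If $\Gamma$ is preperiodic, this sequence takes finitely many values, so $\mb_f(P)=0$.
\end{proof}

\section{Approximate symmetries of the Julia set}\label{sec:sym}

This section is purely analytic. Let $f\in\C[z]$ be monic and centered of degree $d$, with $\mu$, $g$, $R$ and $H_f$ as in Section \ref{sec:dynamics}. We fix
\[
M=512d^2+2.
\]
Given a point $z\in\J_f$, we abbreviate $B_s=B(z,R^{-s})$.

\begin{defn}\label{def:sym}
An {\bf $\eps$-symmetry at $z$} is a holomorphic map $\varphi\colon B_M\to\C$ such that $|\varphi|\leq R^{40}$, the derivative $\varphi'$ has no zeros, and
\[
\|\mu-\lambda\varphi^*\mu\|_{B_M}^2\leq\eps\log R\qquad\text{for some }\lambda\in[1/d,1].
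\]
\end{defn}

The following proposition is a stable form of Levin's theorem that is uniform in $f$. The error $\eps\log R$ that it tolerates is unbounded as $f$ varies. This is the source of the factor $h(f)$ in our theorems.

\begin{prop}\label{prop:rigid}
Given $d\geq2$ and $\eta,A>0$, there are an integer $N\geq2$ and $\eps\in(0,1]$ with the following property. If $\operatorname{dist}(f,\E)\geq\eta$, $z\in H_f$, and $\varphi_1,\dots,\varphi_N$ are $\eps$-symmetries at $z$, then
\[
\frac1{N(N-1)}\sum_{i\neq j}\log^+\frac1{|\varphi_i(z)-\varphi_j(z)|}\geq A\log R.
\]
\end{prop}

\begin{proof}
Suppose not. For each $N\geq2$, choose a counterexample $(f,z,\varphi_1,\dots,\varphi_N)$ with $\eps=1/N$. We omit the dependence on $N$ from the notation and let $N\to\infty$.

Fix any $N_0\geq2$. By averaging over subsets, for $N\geq N_0$ we can select $N_0$ of the maps for which the mean over pairs is still less than $A\log R$. These maps satisfy
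\begin{equation}\label{eq:separated}
|\varphi_i(z)-\varphi_j(z)|\geq R^{-S}\quad(i\neq j),\qquad\text{where }S=\lceil AN_0^2\rceil.
\end{equation}
After passing to a subsequence, either $R$ is bounded or $R\to\infty$. In each case we find a value of $N_0$ for which \eqref{eq:separated} is impossible.

\medskip
\noindent\emph{Case 1: $R$ is bounded.} The coefficients of $f$ are then bounded. So we may assume that $f\to f_\infty$, $z\to z_\infty$ and $R\to R_\infty$. The map $f_\infty$ is not exceptional. The Green functions converge locally uniformly, so $\mu$ converges weakly to $\mu_\infty=\mu_{f_\infty}$. By Lemma \ref{lem:heavy}, every neighborhood of $z_\infty$ has positive mass for $\mu_\infty$. Thus $z_\infty\in\J_{f_\infty}$.

Put $U=B(z_\infty,R_\infty^{-M}/2)$. Let $\mathcal S$ be the set of holomorphic maps $\varphi$ on $U$ with $|\varphi|\leq R_\infty^{40}$ and $\lambda\varphi^*\mu_\infty=\mu_\infty|_U$ for some $\lambda\in[1/d,1]$. This set is compact for locally uniform convergence, by Montel's theorem and the continuity of the Green function. It contains no constants. By Theorem \ref{thm:levin} it is finite.

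Take $N_0=\#\mathcal S+2$. Along a subsequence, each of the $N_0$ selected maps converges on $U$, and so does its constant $\lambda$. By \eqref{eq:CS}, the limit maps belong to $\mathcal S$. By \eqref{eq:separated}, they take distinct values at $z_\infty$. This is a contradiction.

\medskip
\noindent\emph{Case 2: $R\to\infty$.} The statements below hold for large $N$, uniformly over all $\eps$-symmetries at $z$. Let $\chi_{w,s}(t)$ be the continuous function that equals $1$ on $B(w,R^{-s})$, vanishes outside $B(w,R^{1-s})$, and is affine in $\log|t-w|$ in between. Its energy is $1/\log R$. By \eqref{eq:CS}, every Lipschitz function $\chi$ with this energy and with compact support in $B_M$ satisfies
\begin{equation}\label{eq:test}
\int\chi\,d\mu=\lambda\int\chi\,d\varphi^*\mu+o(1).
\end{equation}

\smallskip
\noindent\emph{Step 1: every $\eps$-symmetry is almost affine.} Applying \eqref{eq:test} to $\chi_{z,M+3}$ gives $\varphi^*\mu(B_{M+2})\geq\kappa_{M+3}/2$. By Jensen's formula, the mean of the subharmonic function $g\circ\varphi$ on $\partial B_{M+1}$ exceeds $g(\varphi(z))$ by at least $\frac12\kappa_{M+3}\log R$. Fix $k$ with $4d^{-k}<\kappa_{M+3}/2$. Lemma \ref{lem:basic}(3) gives a point $t\in\partial B_{M+1}$ with $|\varphi(t)-\varphi(z)|>R^{-5dk}$. Hence $|\varphi'|\geq R^{-5dk}$ somewhere on $\overline{B_{M+1}}$.

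By Cauchy's estimate, the harmonic function $u=\log(R^{M+41}/|\varphi'|)$ is nonnegative on $B(z,R^{-M}/2)$. We have just seen that it is $O(\log R)$ at one point of $\overline{B_{M+1}}$. Harnack's inequality then gives, throughout $B_{M+1}$,
\[
u=O(\log R),\qquad|\varphi''/\varphi'|=|\nabla u|=O(R^M\log R),
\]
with constants depending only on $d$. Consequently there is an integer $M_1=M_1(d)>0$ such that
\begin{equation}\label{eq:affine}
R^{-M_1}\leq|\varphi'(z)|\leq R^{M_1},\qquad\varphi'=(1+o(1))\varphi'(z)\ \text{ on }B_{M+1}.
\end{equation}
In particular $\varphi(t)-\varphi(t')=(1+o(1))\varphi'(z)(t-t')$ on $B_{M+1}$, so $\varphi$ is injective there. From now on we restrict $\varphi$ to $B_{M+1}$. For $\chi$ as in \eqref{eq:test} with compact support in $B_{M+1}$, we obtain
\begin{equation}\label{eq:transport}
\int\chi\,d\mu=\lambda\int\chi\circ\varphi^{-1}\,d\mu+o(1),
\end{equation}
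where $\chi\circ\varphi^{-1}$ is extended by zero.

\smallskip
\noindent\emph{Step 2: the choice of $N_0$.} Fix an integer $s_1\geq M+3$ with $1/(s_1-1)<\kappa_{M+3}$. By Lemmas \ref{lem:basic}(2) and \ref{lem:heavy}, there is a point $z'\in H_f\cap B_{M+3}$ with $|z'-z|\geq R^{-s_1}$. Put
\[
s_2=s_1+2M_1+4,\qquad r=R^{-s_1-M_1-2}.
\]
Let $w\in\{z,z'\}$. By \eqref{eq:affine}, $\varphi$ maps the support of $\chi_{w,s_2}$ into $B(\varphi(w),r)$. So \eqref{eq:transport} gives
\[
\mu(B(\varphi(w),r))\geq\kappa_{s_2}/2.
\]
A maximal disjoint family of discs of radius $r$ and mass at least $\kappa_{s_2}/2$ has at most $2/\kappa_{s_2}$ members. The concentric discs of radius $2r$ contain all the points $\varphi(w)$.

Take an integer $N_0>(2/\kappa_{s_2})^2$; it depends only on $d$. By the pigeonhole principle, two of the maps in \eqref{eq:separated}, say $\varphi_1$ and $\varphi_2$, satisfy
\begin{equation}\label{eq:close}
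|\varphi_1(z)-\varphi_2(z)|\leq4r,\qquad|\varphi_1(z')-\varphi_2(z')|\leq4r.
\end{equation}
We have $r\leq R^{-2}|\varphi_i'(z)|\,|z'-z|$, so \eqref{eq:affine} and \eqref{eq:close} imply $\varphi_1'(z)=(1+o(1))\varphi_2'(z)$. We label the two maps so that their constants satisfy $\lambda_1\leq\lambda_2$.

\smallskip
\noindent\emph{Step 3: an almost invariant translation.} By Koebe's theorem, $\varphi_2(B_{M+1})$ contains the disc of center $\varphi_2(z)$ and radius $\frac14|\varphi_2'(z)|R^{-M-1}$. Since $r\leq|\varphi_2'(z)|R^{-M-5}$, that disc contains $\varphi_1(B_{M+2})$. We obtain an injective holomorphic map
\[
\psi=\varphi_2^{-1}\circ\varphi_1\colon B_{M+2}\to B_{M+1},\qquad\psi'=1+o(1).
\]
Put $\tau=\psi(z)-z$. Then $\varphi_1(z)-\varphi_2(z)=(1+o(1))\varphi_2'(z)\tau$. From \eqref{eq:separated}, \eqref{eq:affine} and \eqref{eq:close} we get
\begin{equation}\label{eq:translation}
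R^{-S-M_1-1}\leq|\tau|\leq R^{-M-4},\qquad\psi(t)=t+\tau+o(|t-z|)\ \text{ on }B_{M+2}.
\end{equation}

Let $\chi\geq0$ be a Lipschitz function with energy $1/\log R$ and compact support in $B_{M+2}$. The function $\chi\circ\psi^{-1}$ has the same energy and has compact support in $B_{M+1}$. Applying \eqref{eq:transport} to $\varphi_2$ and then to $\varphi_1$, we find
\begin{equation}\label{eq:mass}
\int\chi\circ\psi^{-1}\,d\mu=\lambda_2\int\chi\circ\varphi_1^{-1}\,d\mu+o(1)\geq\int\chi\,d\mu+o(1).
\end{equation}

Finally, put $s_3=S+M_1+3$ and $\chi=\chi_{z,s_3}$. The support of $\chi$ has radius at most $|\tau|/R$. Fix an integer $\ell>1/\kappa_{s_3}$. By \eqref{eq:translation} and induction on $j$, for $0\leq j<\ell$ the function $\chi\circ\psi^{-j}$ is supported within distance $o(|\tau|)$ of $z+j\tau$. These $\ell$ supports lie in $B_{M+2}$ and are pairwise disjoint. By \eqref{eq:mass} and Lemma \ref{lem:heavy}, each of them has mass at least $\kappa_{s_3}-o(1)$. This is impossible, since $\mu$ is a probability measure.
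\end{proof}

\section{The multivariate Lang--Lehmer bound}\label{sec:proof}

We now combine Sections \ref{sec:arith} and \ref{sec:sym}. Both theorems will follow from the next proposition.

\begin{prop}\label{prop:key}
There are an integer $N_1$ and a number $\eps_1>0$, depending only on $d$, with the following property. Let $f\in\Zb[z]$ be monic of degree $d$ and not exceptional. For $1\leq k\leq N_1$, let $X_k,Y_k$ be nonconstant rational functions on a smooth connected projective curve $C_k$ over $\Qb$. Suppose that
\begin{equation}\label{eq:hyp}
\operatorname{genus}(C_k)\leq\deg X_k\leq\deg Y_k\leq d\deg X_k,\qquad\langle X_k,Y_k\rangle\leq\eps_1h(f)\deg X_k.
\end{equation}
Then $\Gamma_{X_k,Y_k}=\Gamma_{X_l,Y_l}$ for some $k\neq l$.
\end{prop}

\begin{proof}
Take $\eta$ from Lemma \ref{lem:remote} and $A=8000d$. Let $N$ and $\eps$ be given by Proposition \ref{prop:rigid}, and set
\[
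N_1=4N,\qquad\eps_1=\frac{\eps}{384\,dN_1}.
\]
For each embedding $\sigma$ define the nonnegative numbers
\[
t_k=\int g(Y_k)\,d\nu_{X_k}+\deg X_k\,\|\nu_{X_k}-\nu_{Y_k}\|^2.
\]
By \eqref{eq:pairing}, Proposition \ref{prop:hodge} and \eqref{eq:hyp},
\begin{equation}\label{eq:tk}
\Av t_k\leq3\eps_1h(f).
\end{equation}

Fix $\sigma$. We conjugate $\sigma f$ by a translation so that it is centered, and we translate all the $X_k$ and $Y_k$ accordingly. This affects neither the $t_k$ nor the differences of values of the $Y_k$. Choose $z$ according to $\mu$, and then choose the points $p_k\in X_k^{-1}(z)$ uniformly and independently.

We first show that the branch through $p_k$ is usually an $\eps$-symmetry. Drop the index $k$, and put $D=\deg X$ and $\lambda=D/\deg Y\in[1/d,1]$. Let $\Sigma$ be the sum of the ramification divisors of $X$ and of $Y$ and the fibers of $Y$ over $0$, $1$ and $\infty$. By the Riemann--Hurwitz formula and \eqref{eq:hyp},
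\[
\deg\Sigma\leq4D+(2+2d)D+3dD\leq8dD.
\]
Let $W$ be the component of $X^{-1}(B(z,2R^{-M}))$ that contains $p$. We discard three events.

\smallskip
(a) \emph{$W$ meets $\Sigma$.} A component of degree $e$ over a disc contains at least $e-1$ ramification points of $X$, counted with multiplicity. So if it meets $\Sigma$, then $e$ is at most twice the degree of the part of $\Sigma$ that it contains. Sum over the components and integrate in $z$. By Lemma \ref{lem:basic}(2), this event has probability at most
\[
\frac{2\deg\Sigma}{D}\,\sup_{w\in\C}\mu(B(w,2R^{-M}))\leq\frac{16d}{M-2}=\frac1{32d}.
\]
Outside this event, $X|_W$ is an isomorphism onto the disc. The map $\varphi=Y\circ(X|_W)^{-1}$ is then holomorphic on $B(z,2R^{-M})$, has no critical point, and omits $0$ and $1$.

\smallskip
(b) \emph{$W$ does not meet $\Sigma$, and $\|\mu-\lambda\varphi^*\mu\|_{B_M}^2>\eps\log R$.} The map $X|_W$ identifies $\mu-\lambda\varphi^*\mu$ with the restriction of $D(\nu_X-\nu_Y)$ to $W$. For a fixed $z$ the components are disjoint, so these squared norms add up to at most $D^2\|\nu_X-\nu_Y\|^2$. Each such component is chosen with probability $1/D$. This event therefore has probability at most $D\|\nu_X-\nu_Y\|^2/(\eps\log R)$.

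\smallskip
(c) \emph{$g(Y(p))>\log R$.} By Markov's inequality, this has probability at most $\int g(Y)\,d\nu_X/\log R$.

\smallskip
Call $p$ \emph{good} if none of the three events occurs. In that case $|\varphi(z)|=|Y(p)|\leq2R$ by \eqref{eq:green}. Schottky's theorem, in the form of Ahlfors \cite{Ahlfors}, states that a holomorphic function $F$ on the unit disc that omits $0$ and $1$ satisfies
\[
\log|F(t)|\leq\frac{1+|t|}{1-|t|}\bigl(7+\log^+|F(0)|\bigr).
\]
It gives $\log|\varphi|\leq3(7+\log 2R)\leq40\log R$ on $B_M$. Thus, if $p_k$ is good, then $Y_k(p_k)$ is the value at $z$ of an $\eps$-symmetry at $z$. Moreover,
\begin{equation}\label{eq:bad}
\operatorname{Prob}(p_k\text{ is not good})\leq\frac1{32d}+\frac{t_k}{\eps\log R}.
\end{equation}

Call $\sigma$ \emph{admissible} if $\operatorname{dist}(\sigma f^\circ,\E)\geq\eta$ and $\sum_kt_k\leq\eps\log R/(32d)$. By \eqref{eq:tk}, the embeddings that fail the second condition contribute at most $(32d/\eps)\,3N_1\eps_1h(f)=h(f)/4$ to $\Av\log R$. By Lemma \ref{lem:remote}, the admissible embeddings therefore contribute at least $h(f)/2$.

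Let $\sigma$ be admissible, and let $H$ be the set given by Lemma \ref{lem:heavy} for $\sigma f^\circ$. The right side of \eqref{eq:bad} is at most $1/(16d)\leq\mu(H)/2$. Conditionally on $z\in H$, the expected number of points $p_k$ that are not good is thus at most $2N$. By Markov's inequality, at least $N$ of the $4N$ points are good with conditional probability at least $1/3$. So Proposition \ref{prop:rigid} applies with probability at least $1/(24d)$. Since $N_1(N_1-1)\leq32N(N-1)$, we obtain
\[
\frac1{N_1(N_1-1)}\sum_{k\neq l}\EE\log^+\frac1{|Y_k(p_k)-Y_l(p_l)|}\geq\frac{A\log R}{768\,d}.
\]
The left side is nonnegative at every embedding. Its average over $\sigma$ is therefore at least $Ah(f)/(1536d)>5h(f)$. If the curves $\Gamma_{X_k,Y_k}$ were pairwise distinct, Lemma \ref{lem:liouville} would bound that average by $(3+2\eps_1)h(f)\leq5h(f)$.
\end{proof}

We can now prove the main results, with
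\[
c(d)=\eps_1d^{-N_1-2}.
\]

\begin{proof}[Proof of Theorem $\ref{thm:genus}(1)$]
Let $\Gamma$ be the curve $P=0$ and $C$ its normalization. Let $x,y$ be the coordinate functions on $C$, of degrees $D_1,D_2$. Take $a\geq0$ minimal with $d^aD_1\geq\max(\gamma,D_2)$. Then take $b\geq0$ minimal with $d^bD_2\geq d^aD_1$. We have
\begin{equation}\label{eq:ab}
\gamma\leq d^aD_1\leq d^bD_2\leq d^{a+1}D_1\leq d^2(\gamma+D_1+D_2-1).
\end{equation}
For $1\leq k\leq N_1$, put $X_k=f^{a+k}\circ x$ and $Y_k=f^{b+k}\circ y$. The conditions on the degrees in \eqref{eq:hyp} hold by \eqref{eq:ab}. Proposition \ref{prop:hodge} gives
\[
\frac{\langle X_k,Y_k\rangle}{\deg X_k}=\frac{d^{b+k}\,\mb_f(P)}{D_1}\leq d^{N_1+2}\,\frac{\gamma+D_1+D_2-1}{D_1D_2}\,\mb_f(P).
\]
If the asserted inequality fails, the right side is less than $\eps_1h(f)$. Proposition \ref{prop:key} then shows that $(f^a,f^b)(\Gamma)$ is preperiodic. The map $(f^a,f^b)$ is finite and commutes with $(f,f)$, so $\Gamma$ is preperiodic as well. This contradicts the hypothesis.
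\end{proof}

The passage to more variables uses one further consequence of Proposition \ref{prop:key}.

\begin{lem}\label{lem:finite}
Let $f$ be as in Theorem $\ref{thm:genus}$ and let $D_1,D_2\geq1$. There are only finitely many preperiodic curves over $\Qb$ whose projections have degrees $D_1$ and $D_2$.
\end{lem}

\begin{proof}
We may also fix the genus, and with it the integers $a,b$ in \eqref{eq:ab}. By Lemma \ref{lem:zero} and Proposition \ref{prop:hodge}, each of these curves has $\langle f^a\circ x,f^b\circ y\rangle=0$. By Proposition \ref{prop:key}, they have fewer than $N_1$ distinct images under the finite map $(f^a,f^b)$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:genus}(2)$]
For $\xi\in\Zb^{\,n-2}$, put $P_\xi=P(x_1,x_2,\xi)$. We claim that there is a nonzero polynomial $V$ over $\Qb$ such that
\begin{equation}\label{eq:slice}
\mb_f(P_\xi)\geq c(d)h(f)\qquad\text{whenever }V(\xi)\neq0.
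\end{equation}

The polynomial $P\,\partial_1\partial_2P-\partial_1P\,\partial_2P$ is nonzero, because the irreducible polynomial $P$ divides neither $\partial_1P$ nor $\partial_2P$. Hence, for $\xi$ outside a proper Zariski closed set, $P_\xi$ is not the product of a polynomial in $x_1$ and a polynomial in $x_2$. It then has a primitive irreducible factor $F$ involving both variables.

By Lemma \ref{lem:finite}, up to units there are finitely many such polynomials $F_1,\dots,F_r$ of degree at most $\deg P$ that define preperiodic curves. None of them divides $P$, since $P$ is irreducible and involves $x_3$. So each condition $F_i\mid P_\xi$ defines a proper Zariski closed set of parameters $\xi$. Outside all these sets the curve $F=0$ is not preperiodic, and part (1) gives $\mb_f(P_\xi)\geq\mb_f(F)\geq c(d)h(f)$. This proves \eqref{eq:slice}.

For $\delta>0$, consider the continuous functions on $\C^{n-2}$ given by
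\[
u_\sigma(\xi)=\iint\log\bigl(|(\sigma P)(z_1,z_2,\xi)|+\delta\bigr)\,d\mu(z_1)\,d\mu(z_2).
\]
Let $Z_k\subset\Zb^{\,n-2}$ be the multiset of $(n-2)$-tuples of roots of $f^k$. Under each embedding these multisets are uniformly bounded. They equidistribute towards $\mu^{\otimes(n-2)}$ by Brolin's theorem \cite{Brolin}, since $f$ is not conjugate to $z^d$. This measure gives no mass to a hypersurface, so the proportion of $\xi\in Z_k$ with $V(\xi)=0$ tends to $0$. For every other $\xi\in Z_k$, \eqref{eq:slice} gives $\Av u_\sigma(\sigma\xi)\geq c(d)h(f)$. Averaging over $Z_k$ and letting $k\to\infty$, we obtain
\[
\Av\int\log(|\sigma P|+\delta)\,d\mu^{\otimes n}\geq c(d)h(f).
\]
The result follows by monotone convergence as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:main}$]
Variables that do not occur in $P$ do not affect the measure, so we discard them. Since $f$ and $P$ have rational coefficients, $\mb_f(P)=\m_f(P)$ and $h(f)=\log\diam\J_f$. Write $P=F_1\cdots F_r$, where the $F_i$ are primitive and irreducible over $\Qb$. They are Galois conjugate up to units. Hence each of them involves all the variables, and for $n=2$ either all or none of the curves $F_i=0$ are preperiodic.

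By Lemma \ref{lem:zero}, $P$ has the form described in (1) exactly when $n=2$ and these curves are preperiodic. In that case $\m_f(P)=\sum_i\mb_f(F_i)=0$. In every other case, Theorem \ref{thm:genus} gives $\m_f(P)\geq\mb_f(F_1)\geq c(d)h(f)>0$.
\end{proof}

\section{Sharpness of the bounds}\label{sec:sharp}

Let $f\in\Zb[z]$ be monic of degree $d$ and not exceptional. The first two examples show that our lower bounds are attained for every such $f$, up to a factor depending on $d$. We will use the following observation. If $v\neq0$ and $w\in\J_f$ is extremal in the direction $v$, then $w+v\notin\K_f$, and so $g(w+v)>0$.

\begin{exm}\label{ex:line}
We have $\mb_f(x-y-1)=\Av\int g(w+1)\,d\mu(w)$. This is positive by the observation above. For $w$ in the Julia set, $g(w+1)\leq\log(R+1)\leq2\log R$. Thus
\[
0<\mb_f(x-y-1)\leq2h(f).
\]
So the infimum of the positive measures in Theorem \ref{thm:main} lies between $c(d)\log\diam\J_f$ and $2\log\diam\J_f$. For $n\geq3$, the polynomial $\sum_{i<n}(x_i-x_n)$ has measure at most $h(f)+\log n$. The dependence on $f$ is therefore optimal for each $n$.
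\end{exm}

\begin{exm}
Let $\beta\in\Zb$ be a fixed point of $f$, and put $P_k=f^k(y-x+\beta)-x$ for $k\geq1$. This polynomial is primitive and irreducible. Its curve is parametrized birationally by $t\mapsto(f^k(t),f^k(t)+t-\beta)$, so $\gamma=0$ and $D_1=D_2=d^k$. By Proposition \ref{prop:hodge} and \eqref{eq:pairing},
\[
\mb_f(P_k)=d^k\Av\int g(f^k(t)+t-\beta)\,d\mu(t)\leq d^k\Av\log(2R)\leq2d^kh(f).
\]
Since $\mu$ is mixing, the integral tends to $\iint g(w+t-\beta)\,d\mu(w)\,d\mu(t)>0$. So the curve is not preperiodic for large $k$, and Theorem \ref{thm:genus}(1) gives $\mb_f(P_k)\geq\frac12c(d)\,d^kh(f)$. Hence that bound is sharp in $f$ and in the degrees simultaneously.
\end{exm}

\begin{exm}
The constant must depend on $d$. Take $f(z)=z^{d-1}(z-t)$ with $t$ a large positive integer. Then $0,t\in\K_f$, so $\diam\J_f\geq t$. The Julia set lies in $B(0,3)\cup B(t,3)$, and the second disc has mass $1/d$. Hence $\m_f(x-y-1)\leq\log7+\frac2d\log(t+7)$. Letting $t\to\infty$ shows that $c(d)\leq2/d$.
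\end{exm}

Because the upper and lower bounds have the same order in $f$, the height cancels in the following purely algebraic consequence.

\begin{cor}
For every monic $f\in\Zb[z]$ of degree $d\geq2$ that is not exceptional, and for all $a,b\geq0$, the polynomial $f^a(x)-f^b(y)-1$ has at most $2/c(d)$ irreducible factors over $\C$.
\end{cor}

\begin{proof}
By the invariance of $\mu$ and Example \ref{ex:line}, this polynomial has measure at most $2h(f)$. Each component of its zero set is mapped by $(f^a,f^b)$ onto the line $x=y+1$. So each component has positive measure by Proposition \ref{prop:hodge}, and it is not preperiodic by Lemma \ref{lem:zero}. By Theorem \ref{thm:genus}(1), each irreducible factor contributes at least $c(d)h(f)$.
\end{proof}

\end{document}
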